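\documentclass[11pt,letterpaper]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\p}{\partial}
\newcommand{\Hau}{\mathcal{H}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\bx}{\mathbf{x}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Div}{div}

\begin{document}
\title[Energy identity with square integrable tension]{Energy identity for Ginzburg--Landau approximations with square integrable tension and for their heat flows}
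\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a Riemannian manifold of dimension $m\geq3$ and let $F$ be a potential vanishing nondegenerately on a closed manifold $N\subset\R^J$. For critical points of $\int_M\frac12|du|^2+\epsilon^{-2}F(u)$ with the Chen--Struwe potential, X.~Li showed that the density of the defect measure arising as $\epsilon\to0$ is a sum of energies of harmonic spheres. We prove this identity, and the rectifiability of the defect measure, for every sequence of smooth maps of bounded energy whose tension $\Delta u-\epsilon^{-2}DF(u)$ is bounded in $L^2$. Both conclusions fail if $L^2$ is replaced by $L^p$ with $p<2$. As a consequence, the energy identity holds at almost every time for the Ginzburg--Landau heat flow and for limits of smooth harmonic map heat flows, for every closed target. Lin--Wang had obtained the parabolic identity for round spheres.
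\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $(M,g)$ be a smooth Riemannian manifold without boundary, of dimension $m\geq3$, and let $N\subset\R^J$ be a smooth closed submanifold. We consider the penalized energy density and the associated \emph{tension}
\[
e_\epsilon(u)=\frac{|du|^2}{2}+\frac{F(u)}{\epsilon^2},\qquad
\tau_\epsilon(u)=\Delta u-\frac{DF(u)}{\epsilon^2},\qquad u\in C^\infty(M,\R^J).
\]
The potential $F:\R^J\to[0,\infty)$ is smooth, its zero set is $N$, and
\begin{equation}\label{F}
D^2F>0\text{ on }(TN)^\perp,\qquad \liminf_{|\xi|\to\infty}F(\xi)>0,\qquad |DF|+|D^2F|\leq C(1+F).
\end{equation}
One example is the potential of Chen--Struwe \cite{CS}, which equals $\dist(\cdot,N)^2$ near $N$ and a positive constant far from $N$. Another is $(1-|\xi|^2)^2$.

If $\epsilon_i\to0$ and the maps $u_i$ have locally bounded energy, then along a subsequence $u_i\rightharpoonup u$ in $W^{1,2}_{loc}$ and
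\begin{equation}\label{defect}
e_{\epsilon_i}(u_i)\,dx\to\tfrac12|du|^2dx+\nu
\end{equation}
as Radon measures. Here $\nu\geq0$ is the \emph{defect measure}. A \emph{harmonic sphere} is a nonconstant harmonic map $b:\Sp^2=\R^2\cup\{\infty\}\to N$, and we write $E(b)=\frac12\int|db|^2$.

For critical points, that is for $\tau_{\epsilon_i}(u_i)=0$, Lin--Wang \cite{LW1,LW2} proved that $\nu$ is $(m-2)$-rectifiable. When the domain is a surface or the target is a round sphere, they also expressed its density as a sum of energies of harmonic spheres. Li \cite[Theorem 1.1]{Li1} extended this \emph{energy identity} to critical points in all dimensions and for all targets, with the Chen--Struwe potential. We show that the equation can be replaced by an $L^2$ bound.

\begin{thm}\label{main}
Let $\epsilon_i\to0$ and $u_i\in C^\infty(M,\R^J)$, and suppose that
\[
e_{\epsilon_i}(u_i)+|\tau_{\epsilon_i}(u_i)|^2\quad\text{is bounded in }L^1_{loc}(M).
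\]
Let $u_i\rightharpoonup u$ with defect measure $\nu$. Then $\nu=\theta\,\Hau^{m-2}\llcorner\Sigma$, where $\Sigma$ is countably $(m-2)$-rectifiable. For $\Hau^{m-2}$-a.e.\ $x\in\Sigma$ there are finitely many harmonic spheres $b_1,\dots,b_n$ with
\[
\theta(x)=\sum_{j=1}^nE(b_j).
\]
Each $b_j$ is a bubble of the sequence at $x$. Namely, along a subsequence and for suitable $x_i\to0$ in $T_xM$ and $r_i\to0$, the maps $u_i(\exp_x(x_i+r_i\,\cdot))$ converge weakly in $W^{1,2}_{loc}$ to $b_j$ composed with the projection onto $(T_x\Sigma)^\perp\cong\R^2$.
\end{thm}

The tension is not required to tend to zero. When it vanishes, $\Sigma$ agrees with $\operatorname{supp}\nu$ up to an $\Hau^{m-2}$-null set, and one recovers the theorem of \cite{Li1}. Maps into $N$ are covered as well. For these we write $\tau(v)$ for the tangential part of $\Delta v$.

\begin{cor}\label{constrained}
The conclusions of Theorem \ref{main} hold for weakly convergent sequences $v_i\in C^\infty(M,N)$ with $|dv_i|^2+|\tau(v_i)|^2$ bounded in $L^1_{loc}$. The energy density in \eqref{defect} is then $\frac12|dv_i|^2$.
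\end{cor}

An $L^2$ bound on the tension is exactly what a gradient flow supplies. This gives our main application.

\begin{thm}\label{flow}
Let $I$ be an open interval, $\epsilon_i\to0$, and let $u_i:M\times I\to\R^J$ be smooth solutions of
\[
\p_tu_i=\Delta u_i-\epsilon_i^{-2}DF(u_i)
\]
with $e_{\epsilon_i}(u_i)+|\p_tu_i|^2$ bounded in $L^1_{loc}(M\times I)$. There is a subsequence along which, for every $t\in I$, the maps $u_i(t)$ converge weakly with a defect measure $\nu_t$. For a.e.\ $t\in I$, the measure $\nu_t$ satisfies the conclusions of Theorem \ref{main}. The same is true for smooth solutions $v_i:M\times I\to N$ of $\p_tv_i=\tau(v_i)$.
\end{thm}

On a closed manifold $M$ the assumed bound follows from a bound on the initial energies. So Theorem \ref{flow} applies to the approximations by which Chen--Struwe constructed global weak harmonic map flows. Finally, the exponent $2$ cannot be lowered.

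\begin{prop}\label{sharp}
Let $M$ be a flat torus of dimension $m\geq3$, let $F$ be the Chen--Struwe potential, and suppose that $N$ carries a harmonic sphere. Then \emph{every} finite Radon measure on $M$ is the defect measure of a sequence of smooth maps with $\epsilon_i\to0$ and $\tau_{\epsilon_i}(u_i)\to0$ in $L^p$ for all $1\leq p<2$.
\end{prop}

\vspace{1em}

On surfaces, bubbling was discovered by Sacks--Uhlenbeck \cite{SU}, and the energy identity for harmonic maps is due to Jost \cite{Jo} and Parker \cite{Pa}. Ding--Tian \cite{DT} proved it for maps with tension bounded in $L^2$. By Wang--Wei--Zhang \cite{WWZ}, a bound in any $L^p$ with $p>1$ suffices. Proposition \ref{sharp} shows that the threshold is different once $m\geq3$.

For stationary harmonic maps in higher dimensions, Lin \cite{Lin} proved that $\nu$ is rectifiable. Lin--Rivi\`ere \cite{LR} derived the energy identity from an $L^1$ bound on the Hessian, which they verified for round spheres. General targets were settled by Naber--Valtorta \cite{NV2}, following their work on Yang--Mills connections \cite{NV1}, and \cite{Li1} builds on their method. The Hessian bound for general targets has now been obtained by Dai--Wang--Wang \cite{DWW} and by Li \cite{Li2}. All these results concern exact solutions.

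Less is known in the presence of a forcing term. Moser \cite{Mo} studied the concentration set of maps with $L^2$ tension in dimensions three and four. For heat flows, Lin--Wang \cite{LW3} proved that $\nu_t$ is rectifiable for a.e.\ $t$, derived its law of motion, and established the energy identity when $N$ is a round sphere. As far as we know, the parabolic identity for general targets has remained open in every dimension $m\geq3$. We work with smooth maps throughout, so our results do not contain those of \cite{NV2,DWW,Li2} on stationary maps with singularities.

\subsection{Sketch of the proof}
Blowing up at a typical point gives a sequence on $\R^{m-2}\times\R^2$ whose energy converges to $\theta\,\Hau^{m-2}\llcorner(\R^{m-2}\times\{0\})$. Its tension, potential energy and derivatives along $\R^{m-2}$ tend to zero. As in \cite{Lin}, we use a maximal function to select good slices. On each of them we descend to the scale where a definite amount of density has been lost. The centers found in this way lie close to a graph $z=\gamma(y)$ with small Lipschitz constant. If the region around the graph and above the stopping scales carries no energy in the limit, the theorem follows by induction on $\theta$.

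From Naber--Valtorta \cite{NV2}, and its adaptation in \cite{Li1}, we take the notion of such an \emph{annular region} and the splitting of its energy into tangential, angular and radial parts. We also take from them the idea of comparing the last two parts by dilating in the normal directions. The following points are handled differently.
\begin{itemize}
\item The scale invariant quantity is $r^{4-m}\int_{B_r}|\tau|^2$, so our hypothesis is supercritical for $m>4$. Monotonicity can fail at some points, and small energy gives no pointwise bound. We prove instead that small energy gives compactness in $L^2$ up to an error controlled by the tension (Theorem \ref{small}). The proof combines the Bochner formula of \cite{CS} with Hedberg's interpolation argument \cite{Hed}, after removing a set of small capacity.
\item The angular energy is estimated by compactness, one shell at a time. The convexity argument familiar from \cite{Pa,NV2} is applied only to harmonic functions of two variables.
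\item The radial estimate in \cite{NV2,Li1} relies on best planes and best approximating submanifolds, and on their Euler--Lagrange equations. We use ordinary mollifications $\bar\gamma_r$ of $\gamma$ and test the stress tensor with a single vector field. The resulting curvature error is bounded by a Littlewood--Paley square function of $\gamma$, of the kind appearing in Dorronsoro's theorem \cite{Do}. It is small simply because $\Lip\gamma$ is small.
\end{itemize}
No result of \cite{NV2,Li1} is used in the proofs.

\subsection{Outline of the paper}
Section \ref{s:pre} contains the compactness theorem and the proof of rectifiability. In Section \ref{s:ann} we construct annular regions and deduce Theorem \ref{main}, Corollary \ref{constrained} and Theorem \ref{flow} from the vanishing of their energy, Theorem \ref{vanish}. That theorem is proved in Sections \ref{s:graph}--\ref{s:rad}. Section \ref{s:sharp} proves Proposition \ref{sharp}.

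\section{Preliminaries}\label{s:pre}
Put $k=m-2$ and write $x=(y,z)\in\R^k\times\R^2$. Euclidean balls in $\R^m$, $\R^k$, $\R^2$ are denoted by $B_r$, $B^k_r$, $B^2_r$, and geodesic balls by $B^g_r$. The Euclidean metric is $g_0$, and $\omega_k=|B^k_1|$. Unless indicated otherwise, constants depend only on $m$ and $F$.

To a triple $(g,\epsilon,u)$ with $g,u$ smooth and $\epsilon>0$ we attach $e=e_\epsilon(u)$, $\tau=\tau_\epsilon(u)$ and
\[
f=\frac{DF(u)}{\epsilon^2},\quad \mu=e\,d\mathrm{vol}_g,\quad
\Theta(x,r)=\frac{\mu(B^g_r(x))}{\omega_kr^k},\quad
h=|\p_yu|^2+\frac{F(u)}{\epsilon^2}+|\tau|^2 .
\]
The last quantity is defined on domains in $\R^m$. For sequences, all these objects carry an index $i$. The \emph{rescaling at} $(x_0,r)$ is the triple $(g_{jl}(x_0+r\,\cdot),\ \epsilon/r,\ u(x_0+r\,\cdot))$. Rescaling multiplies both $e$ and $\tau$ by $r^2$.

\subsection{Harmonic spheres}
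We use the following classical facts.
\begin{thm}[\cite{Hel,SU}]\label{2d}
A weakly harmonic map of finite energy from the complement of a finite subset of $\R^2$ into $N$ extends to a smooth harmonic map on $\Sp^2$. The energies of harmonic spheres in $N$ have a positive lower bound.
\end{thm}

\subsection{The potential and the stress tensor}
Fix a small tubular neighborhood $\mathcal U$ of $N$, with nearest point projection $\pi$. By \eqref{F}, both $\sqrt F$ and $|DF|$ are comparable to $\dist(\cdot,N)$ in $\mathcal U$, and $F\geq c>0$ outside $\mathcal U$. Choose $\chi\in C_c^\infty(\mathcal U)$ equal to $1$ near $N$. Let $P(\xi)$ be $\chi(\xi)$ times the orthogonal projection onto $T_{\pi(\xi)}N$, and let $\fn(\xi)=\chi(\xi)(\xi-\pi(\xi))$. On $N$ we have $D\fn=\mathrm{Id}-P$, $D^2F\geq0$ and $PD^2F=0$. Taylor's formula and \eqref{F} therefore give, on all of $\R^J$,
\begin{equation}\label{pot}
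D^2F\geq-C(F+|DF|),\qquad |DF|\leq C(\sqrt F+F),\qquad |P\,DF|+|\fn|^2\leq CF .
\end{equation}
Since $\Delta u=f+\tau$, it follows that for every $\R^J$-valued test function $\varphi$,
\begin{equation}\label{eq}
|\Delta u|\leq C\big((1+\epsilon^{-1})\sqrt h+h\big),\qquad
\Big|\int\langle du,d(P(u)\varphi)\rangle\Big|\leq C\int|\varphi|(\sqrt h+h).
\end{equation}

The stress tensor $T(X,Y)=e\,g(X,Y)-\langle du(X),du(Y)\rangle$ satisfies $\Div T=-\langle\tau,du\rangle$. Hence, for every compactly supported Lipschitz vector field $X$,
\begin{equation}\label{stress}
\int T:\nabla X=\int\langle\tau,du(X)\rangle .
\end{equation}

\begin{lem}\label{monolem}
Suppose $\|g-g_0\|_{C^3(B_2(x))}\leq\kappa\leq\kappa(m)$, and put $\mathfrak t(r)=r^{-k}\int_{B^g_r(x)}|\tau|^2$. For $0<s\leq r\leq1$,
\begin{gather}
\p_r\Theta(x,r)\geq-C\kappa\,\Theta(x,r)-C\sqrt{\Theta(x,r)\,\mathfrak t(r)},\label{mono1}\\
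\sqrt{\Theta(x,s)}\leq \exp(C\kappa)\Big(\sqrt{\Theta(x,r)}+C\int_s^r\sqrt{\mathfrak t(t)}\,dt\Big).\label{mono2}
\end{gather}
\end{lem}
\begin{proof}
Let $\varrho=\dist_g(\cdot,x)$ and $X=\varrho\nabla\varrho$. Then $|\nabla X-\mathrm{Id}|\leq C\kappa\varrho$ on the normal ball $B^g_1(x)$. Also $\operatorname{tr}T\geq ke$ and $T(\nabla\varrho,\nabla\varrho)\leq e$. The divergence theorem gives
\[
r\int_{\p B^g_r(x)}e\geq(k-C\kappa r)\int_{B^g_r(x)}e-r\int_{B^g_r(x)}|\tau||du| .
\]
This implies \eqref{mono1}. Integrating the resulting inequality for $\sqrt\Theta$ gives \eqref{mono2}.
\end{proof}

\subsection{Compactness at small energy}
The next result takes the place of $\varepsilon$-regularity. It holds for every $\epsilon>0$.

\begin{thm}\label{small}
There are $\varepsilon_0,a',C>0$ and a compact set $\mathcal K\subset L^2(B_1,\R^{J\times m})$, depending only on $m$ and $F$, with the following property. Let $(g,\epsilon,u)$ be defined on $B_4$, with $\|g-g_0\|_{C^3}\leq\varepsilon_0$. Put
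\[
\D=\int_{B_4}|\tau|^2,\qquad \E=\mu(B_4)+\D .
\]
If $0<\E\leq\varepsilon_0$, then
\[
\dist_{L^2(B_1)}\big(du,\sqrt{\E}\,\mathcal K\big)^2\leq C\D,\qquad
\int_{B_1}\frac{F(u)}{\epsilon^2}\leq C(\D+\epsilon^{a'}\E).
\]
\end{thm}
\begin{proof}
Let $a=1/(32m)$ and $p=4-2a$. Until $\varepsilon_0\leq1$ is fixed in Step 3, constants are independent of it.

\emph{Step 1: the bad set.} For $x\in\overline B_2$ let $r_x$ be the largest $r\in(0,1]$ with $\int_{B_r(x)}|\tau|^2\geq\varepsilon_0r^{m-p}$. Put $r_x=0$ if there is no such $r$. For $r_x\leq t\leq1$ we have $\sqrt{\mathfrak t(t)}\leq C\sqrt{\varepsilon_0}\,t^{a-1}$, which is integrable at $0$. By \eqref{mono2} and $\mu(B_4)\leq\varepsilon_0$,
\begin{equation}\label{morrey}
\mu(B_r(x)\cap B_4)\leq C\varepsilon_0r^k\qquad\text{for all }r\geq r_x .
\end{equation}
The positive radii $r_x$ are bounded away from zero, because $\tau$ is smooth. By Vitali's lemma there are finitely many disjoint balls $B_{r_j}(x_j)$, with $r_j=r_{x_j}$, such that the balls $B_{5r_j}(x_j)$ cover $\{x:r_x>0\}$. They satisfy $\varepsilon_0\sum r_j^{m-p}\leq\D$. On $B_4$ set
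\[
\psi(x)=\max_j\min\{1,(6-|x-x_j|/r_j)_+\},
\]
with $\psi=0$ if there are no balls. Then $r_x=0$ wherever $\psi(x)<1$. Since $r_j^k\leq r_j^{m-p}$, \eqref{morrey} gives
\begin{equation}\label{bad}
\int|\nabla\psi|^p\leq C\D/\varepsilon_0,\qquad \mu(\{\psi>0\})\leq C\D .
\end{equation}

\emph{Step 2: a weighted Bochner inequality.} Put $H=|\nabla du|^2+|f|^2$ and $Y=\nabla e-\langle\tau,\nabla u\rangle$. Bochner's formula and $\Delta u=f+\tau$ give
\[
\Div Y=H-|\tau|^2+2\epsilon^{-2}D^2F(u)[\nabla u,\nabla u]+\mathrm{Ric}(\nabla u,\nabla u).
\]
By \eqref{pot} the third term is at least $-C(e+|f|)e$. Hence
\[
\Div Y\geq\tfrac12H-|\tau|^2-C(e^2+e),\qquad |\nabla e|\leq2\sqrt{eH},\qquad |Y|\leq2\sqrt e\,(\sqrt H+|\tau|).
\]
Let $w=1+e/\E$ and $v=w^{(1-a)/2}$. Then $\int_{B_4}w\leq C$ and $|\nabla v|^2\leq w^{-a}H/\E$. Take a Lipschitz function $0\leq\phi\leq1$ with compact support in $B_4$. As $e\leq\E w$,
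\[
|Y|\,|\nabla(\phi^2w^{-a})|\leq4w^{-a}(\sqrt H+|\tau|)\big(\phi|\nabla\phi|\sqrt{\E w}+a\phi^2\sqrt H\big).
\]
Multiply the inequality for $\Div Y$ by $\phi^2w^{-a}/\E$ and integrate by parts. Since $4a<1/8$, Young's inequality yields
\begin{equation}\label{cacc}
Q(\phi):=\int|\nabla(\phi v)|^2+\frac1\E\int\phi^2w^{-a}H
\leq C+C\E\int\phi^2w^{2-a}+C\int w^{1-a}|\nabla\phi|^2 .
\end{equation}

\emph{Step 3: absorption.} Let $\Psi=\max\{|x|/2,\psi\}$. For $\frac12\leq t\leq1$ put
\[
U_t=\{\Psi<t\}\subset B_2,\qquad A(t)=\E\int_{U_t}w^{2-a}<\infty .
\]
For $\frac12\leq t<t'\leq1$ take $\phi=\min\{1,(t'-\Psi)_+/(t'-t)\}$. For every $s\geq0$ we have $w^{1-a}s^2\leq\E w^{2-a}+\E^{a-1}s^p$, as one sees by comparing $s^2$ with $\E w$. Use this on $U_{t'}$ with $s=|\nabla\psi|/(t'-t)$. By \eqref{bad}, \eqref{cacc} and $\D\leq\E\leq1$,
\begin{equation}\label{Q}
Q(\phi)\leq CA(t')+C\varepsilon_0^{-1}(t'-t)^{-4}.
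\end{equation}

Let $x\in U_t$, so that $\phi(x)=1$ and $r_x=0$. By \eqref{morrey} and $\E\leq\varepsilon_0$, the average of $w\mathbf 1_{B_4}$ over $B_r(x)$ is at most $C_1\varepsilon_0/(\E r^2)$ for every $r>0$. Let $\mathcal M$ be the Hardy--Littlewood maximal operator. Comparing $\phi v$ with its average and using Jensen's inequality, we get
\[
v(x)\leq\Big(\frac{C_1\varepsilon_0}{\E r^2}\Big)^{(1-a)/2}+Cr\,\mathcal M|\nabla(\phi v)|(x).
\]
Choose $r^2=8C_1\varepsilon_0/(\E w(x))$. The first term is then at most $v(x)/2$, and so
\[
\E w(x)^{2-a}=\E w(x)v(x)^2\leq C\varepsilon_0\big(\mathcal M|\nabla(\phi v)|(x)\big)^2 .
\]
The $L^2$ maximal inequality and \eqref{Q} give $A(t)\leq C_2\varepsilon_0A(t')+C(t'-t)^{-4}$. Fix $\varepsilon_0\leq\kappa(m)$ with $C_2\varepsilon_0\leq1/32$. Iterating along $t_j=1-2^{-j-2}$, and using $A(1)<\infty$, we obtain $A(3/4)\leq C$.

\emph{Step 4: conclusion.} Take $t=\frac12$ and $t'=\frac34$, so that $Q(\phi)\leq C$. Let $q=(1-a)m/(m-2)>1$. The Sobolev and Cauchy--Schwarz inequalities give
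\begin{equation}\label{gain}
\int_{U_{1/2}}w^q\leq C,\qquad \int_{U_{1/2}}\sqrt{H}\leq C\sqrt\E .
\end{equation}
By \eqref{bad} and \eqref{gain}, the form $(1-2\psi)_+du/\sqrt\E$ is bounded by a fixed constant in $W^{1,1}(B_1)\cap L^{2q}(B_1)$. So it lies in a fixed compact set $\mathcal K\subset L^2(B_1)$. It differs from $du/\sqrt\E$ only on $\{\psi>0\}$, and \eqref{bad} gives the first assertion.

For the second, let $V=\epsilon^{-2}F(u)/\E\leq w$. Where $u\in\mathcal U$ we have $\sqrt V\leq C\epsilon|f|/\sqrt\E$. Elsewhere $V\geq c\epsilon^{-2}$, so that $\sqrt V\leq C\epsilon V$. Thus $\int_{U_{1/2}}\sqrt V\leq C\epsilon$. Interpolation with $\int_{U_{1/2}}V^q\leq C$ gives $\int_{U_{1/2}}V\leq C\epsilon^{a'}$ for some $a'>0$. The rest of $B_1$ lies in $\{\psi>0\}$, where \eqref{bad} applies.
\end{proof}

\subsection{Symmetric limits}
\begin{defn}
A sequence $(g_i,\epsilon_i,u_i)$, defined on balls exhausting $\R^m$, is \emph{cylindrical} if
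\begin{enumerate}
\item $g_i\to g_0$ in $C^3_{loc}$ and $h_i\to0$ in $L^1_{loc}$;
\item $\mu_i$ converges to a Radon measure $\mu_\infty$ with $\limsup_{R\to\infty}R^{-k}\mu_\infty(B_R)<\infty$.
\end{enumerate}
No condition is imposed on the numbers $\epsilon_i>0$. A harmonic sphere $b$ is a \emph{bubble} of the sequence if, along a subsequence, $u_i(x_i+r_i(y,z))\rightharpoonup b(z)$ in $W^{1,2}_{loc}$ for some bounded sequences $x_i\in\R^m$ and $r_i>0$.
\end{defn}

Fix $\varepsilon_1>0$ such that $4^k\omega_k\varepsilon_1\leq\varepsilon_0$ and every harmonic sphere has energy at least $\varepsilon_1$.

\begin{lem}\label{structure}
For a cylindrical sequence, $\mu_\infty=dy\otimes\sigma$ with
\[
\sigma=\tfrac12|db|^2dz+\sum_j\theta_j\delta_{z_j}.
\]
The sum is finite, $\theta_j\geq\varepsilon_1$, and $b$ is either constant or a bubble of the sequence. If $x_i\to(y,z)$ and $r_i\to r>0$, then
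\begin{equation}\label{limtheta}
\Theta_i(x_i,r_i)\to\int\big(1-|z'-z|^2/r^2\big)_+^{k/2}\,d\sigma(z').
\end{equation}
\end{lem}
We call $\sigma$ the \emph{profile} of the sequence. As $r$ runs from $0$ to $\infty$, the integral in \eqref{limtheta} increases from $\sigma(\{z\})$ to $\sigma(\R^2)$.
\begin{proof}
Insert $X=\zeta\p_{y_j}$, with $\zeta\in C_c^\infty$, in \eqref{stress}. In the limit $\int\p_{y_j}\zeta\,d\mu_\infty=0$, so $\mu_\infty=dy\otimes\sigma$. Spheres are null sets for such a measure, which gives \eqref{limtheta}. The growth condition shows that $\sigma$ is finite.

Let $Z=\{z:\sigma(\{z\})\geq\varepsilon_1\}$. After rescaling, Theorem \ref{small} applies for large $i$ on a small ball about any point outside $\R^k\times Z$. Hence $du_i$ is precompact in $L^2_{loc}$ away from $\R^k\times Z$. Pass to a subsequence such that $\epsilon_i$ converges in $[0,\infty]$ and $u_i-\xi_i\rightharpoonup b$ in $W^{1,2}_{loc}(\R^m)$ for suitable constants $\xi_i$. Then $b=b(z)$, and $\sigma=\frac12|db|^2dz$ outside $Z$.

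If $\lim\epsilon_i>0$, the first inequality in \eqref{eq} shows that $\Delta b=0$ on $\R^2$. As $db\in L^2$, the map $b$ is constant. If $\epsilon_i\to0$, then $\dist(u_i,N)\to0$ locally in measure. So we may take $\xi_i=0$, and $b$ maps into $N$. By strong convergence and \eqref{eq}, $\int\langle db,d(P(b)\varphi)\rangle=0$ for all test functions supported outside $Z$. This is the weak harmonic map equation, and Theorem \ref{2d} applies.
\end{proof}

\subsection{Rectifiability of the defect measure}
We use Preiss' theorem \cite{Pr}: if a Radon measure $\nu$ on a Euclidean space has a positive and finite density $\theta(x)=\lim_{r\to0}\nu(B_r(x))/(\omega_kr^k)$ at $\nu$-a.e.\ $x$, then $\nu=\theta\Hau^k\llcorner\Sigma$ with $\Sigma$ countably $k$-rectifiable. By local isometric embedding, the same holds on $M$.

\begin{prop}\label{rect}
Under the assumptions of Theorem \ref{main}, $\nu=\theta\Hau^k\llcorner\Sigma$ with $\theta>0$ and $\Sigma$ countably $k$-rectifiable. For $\nu$-a.e.\ $x$, choose normal coordinates at $x$ in which $T_x\Sigma=\R^k\times\{0\}$. Then there are a subsequence and $r_i\to0$ such that the rescalings at $(0,r_i)$ are cylindrical with profile $\theta(x)\delta_0$.
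\end{prop}
\begin{proof}
Let $\mu_\infty=\frac12|du|^2dx+\nu$. Pass to a subsequence such that $|\tau_i|^2dx$ converges to a measure $\fm$. In this proof $B_r$ stands for $B_r^g(x)$. By differentiation of measures \cite[2.8--2.9]{Fe}, for $\nu$-a.e.\ $x$ and all small $r$,
\begin{equation}\label{diff}
\mu_\infty(B_r)+\fm(B_r)+r^m\leq C_x\,\nu(B_r).
\end{equation}
Fix such an $x$, and put $\Theta_\infty(r)=\mu_\infty(B_r)/(\omega_kr^k)$. Lemma \ref{monolem} applies near $x$ after a fixed rescaling. Integrate \eqref{mono1}, let $i\to\infty$ and use \eqref{diff}. For almost all small $s<r$ this gives
\[
\Theta_\infty(r)-\Theta_\infty(s)\geq-C'_x\int_s^r\Theta_\infty(t)\,dt .
\]
Since $\Theta_\infty$ is left continuous, $\exp(C_x'r)\Theta_\infty(r)$ is nondecreasing for small $r$. So it has a finite limit $\theta(x)$ as $r\to0$.

Suppose $\theta(x)=0$. By \eqref{diff}, for each small $r$ Theorem \ref{small} applies on $B_{4r}$ when $i$ is large. It writes $du_i$ on $B_r$ as a precompact sequence in $L^2$ plus a remainder of squared norm at most $Cr^2\int_{B_{4r}}|\tau_i|^2$. It also bounds the potential energy in $B_r$ by the same quantity plus $o(1)$. Now $\nu$ is the limit of $(\frac12|du_i-du|^2+\epsilon_i^{-2}F(u_i))\,dx$. Therefore
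\[
\nu(B_r)\leq Cr^2\fm(B_{5r})\leq CC_xr^2\nu(B_{5r})\qquad\text{for all small }r .
\]
Iteration gives $\nu(B_r)=o(r^m)$, contrary to \eqref{diff}. Hence $\theta>0$ $\nu$-almost everywhere.

At almost every point with respect to volume, $\mu_\infty(B_r)=O(r^m)$. So $\nu$ is singular with respect to volume, and $\nu(B_r)/\mu_\infty(B_r)\to1$ for $\nu$-a.e.\ $x$. Preiss' theorem now gives the first assertion.

It follows that at $\nu$-a.e.\ $x$ the rescalings of $\mu_\infty$ converge to $\theta(x)\,dy\otimes\delta_0$. By \eqref{diff}, $r^{2-k}\fm(B_{Rr})\to0$ for each $R$. A diagonal choice gives rescaled triples with $g_i\to g_0$, $\mu_i\to\theta(x)\,dy\otimes\delta_0$ and $\tau_i\to0$ in $L^2_{loc}$. For these, \eqref{stress} with $X=\zeta\cdot(0,z)$ and $0\leq\zeta\in C_c^\infty$ gives
\[
\int\zeta\Big(|\p_yu_i|^2+\frac{2F(u_i)}{\epsilon_i^2}\Big)\leq C\int|z||\nabla\zeta|\,d\mu_i+o(1)\to0 .
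\]
Thus $h_i\to0$ in $L^1_{loc}$.
\end{proof}

\section{Annular regions and bubble scales}\label{s:ann}
By Proposition \ref{rect}, it remains to prove the following statement.

\begin{thm}\label{flat}
If a cylindrical sequence has profile $\theta\delta_0$, then $\theta$ is a finite sum of energies of its bubbles.
\end{thm}

Fix such a sequence with $\theta>0$, so that $\theta\geq\varepsilon_1$. Put $\theta'=\theta-\varepsilon_1/2$. The index $i$ is always taken large.

\subsection{Bubble scales}
Choose $\delta_i>0$ with $\delta_i\to0$ and $\int_{B^k_{10}\times B^2_{10}}h_i\leq\delta_i^2$. Define the compact set
\[
G_i=\Big\{y\in\overline B{}^k_2:\ \int_{B^k_r(y)\times B^2_{10}}h_i\leq\delta_ir^k\ \text{ for all }0<r\leq2\Big\}.
\]
The weak $(1,1)$ maximal inequality gives $|B^k_2\setminus G_i|\leq C\delta_i$. By \eqref{mono2} and \eqref{limtheta},
\begin{equation}\label{almost}
\Theta_i(x,s)\leq\Theta_i(x,r)+o(1)\leq\theta+o(1)\qquad\big(x\in G_i\times\overline B{}^2_1,\ 0<s\leq r\leq1\big),
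\end{equation}
uniformly in $x,s,r$.

Consequently, if $x_i\in G_i\times\overline B{}^2_1$ and $r_i>0$ is bounded, the rescalings at $(x_i,r_i)$ have a cylindrical subsequence, whose profile has mass at most $\theta$. For $r_i\to0$ this follows from \eqref{almost} and the definition of $G_i$. For $r_i\to r>0$ the rescalings are bounded translates and dilates of the original sequence.

For $y\in G_i$ define the \emph{bubble scale}
\[
s_i(y)=\min\Big\{r\in(0,1]:\ \max_{|z|\leq1}\Theta_i((y,z),r)\geq\theta'\Big\}.
\]
By \eqref{limtheta} the set in braces is nonempty and $\sup_{G_i}s_i\to0$. Since $u_i$ is smooth, the minimum exists, $\inf_{G_i}s_i>0$, and $s_i$ is lower semicontinuous. Let $c_i(y)$ be the lexicographically first maximizing $z$ at the radius $s_i(y)$. This is a Borel function of $y$. Put $\bx_i(y)=(y,c_i(y))$.

\begin{lem}\label{regimes}
We have $\sup_{G_i}|c_i|\to0$. Let $y_i\in G_i$, let $r_i$ be bounded, and let $\sigma$ be the profile of a cylindrical subsequence of the rescalings at $(\bx_i(y_i),r_i)$.
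\begin{enumerate}
\item If $r_i/s_i(y_i)\to\infty$, then $\sigma=\tilde\theta\delta_0$ with $\theta'\leq\tilde\theta\leq\theta$.
\item If $r_i=s_i(y_i)$, then every atom of $\sigma$ has mass at most $\theta'$.
\end{enumerate}
\end{lem}
\begin{proof}
In case (1), \eqref{almost} gives $\Theta_i(\bx_i(y_i),tr_i)\geq\theta'-o(1)$ for each small $t>0$. Hence $\sigma(\{0\})\geq\theta'$. The rest of $\sigma$ has mass at most $\varepsilon_1/2$, so it vanishes by Lemma \ref{structure}. Taking $r_i=1$ shows that $c_i(y_i)\to0$ for every choice of $y_i$.

In case (2), fix $z\in\R^2$. For large $i$ we have $|c_i(y_i)+r_iz|\leq1$. Minimality of $s_i(y_i)$ then gives $\Theta_i(\bx_i(y_i)+(0,r_iz),r_i/2)<\theta'$. By \eqref{limtheta}, $\sigma(\{z\})\leq\theta'$.
\end{proof}

\subsection{Annular regions}
\begin{defn}[{cf. \cite[Definition 3.1]{NV2}}]\label{anndef}
Consider a cylindrical sequence, maps $\gamma_i:\R^k\to\R^2$ and functions $\fr_i:\R^k\to(0,\infty)$. Put
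\begin{gather*}
\mathcal W_i=\{(y,r):|y|\leq2,\ \fr_i(y)\leq r\leq1\},\\
\Omega_K(y,r)=B^k_{2r}(y)\times\{z:r/K<|z-\gamma_i(y)|<Kr\}.
\end{gather*}
We call $(\gamma_i,\fr_i)$ \emph{annular data} if the following hold.
\begin{enumerate}
\item[(a1)] $|\gamma_i(0)|+\Lip\gamma_i\to0$ and $\Lip\fr_i\leq1$.
\item[(a2)] There is $\Lambda$ such that $\mu_i(B_{3r}(y,\gamma_i(y)))\leq\Lambda r^k$ for large $i$ and all $(y,r)\in\mathcal W_i$.
\item[(a3)] For each $K>1$, $r^{-k}\mu_i(\Omega_K(y,r))\to0$ uniformly in $(y,r)\in\mathcal W_i$.
\end{enumerate}
With $\rho_i(y,z)=|z-\gamma_i(y)|$, the \emph{annular region} is $\A_i=\{|y|<2,\ \fr_i(y)<\rho_i<1\}$.
\end{defn}

The radius function in the next proposition is the usual one from stopping time constructions of Lipschitz graphs; see \cite{DS}.

\begin{prop}\label{exist}
Let $K_i\to\infty$ with $K_i\sup_{G_i}s_i\to0$, and put
\[
\fr_i(y)=\inf_{y'\in G_i}\big(|y-y'|+K_is_i(y')\big).
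\]
Then $\sup_{B^k_2}\fr_i\to0$. There are maps $\gamma_i$ and numbers $\eta_i\to0$ such that
\begin{equation}\label{close}
|\gamma_i(y)-c_i(y')|\leq2\eta_i\big(|y-y'|+K_is_i(y')\big)\qquad(y\in\R^k,\ y'\in G_i),
\end{equation}
and $(\gamma_i,\lambda\fr_i)$ are annular data for every fixed $\lambda\in(0,1]$.
\end{prop}
\begin{proof}
The function $\fr_i$ is positive and $1$-Lipschitz. It tends to zero uniformly on $B_2^k$ because $|B^k_2\setminus G_i|\to0$. Set
\[
\eta_i=\sup_{y,y'\in G_i}\frac{|c_i(y)-c_i(y')|}{|y-y'|+K_is_i(y)+K_is_i(y')}.
\]
Suppose that along a subsequence this quotient is bounded below by a positive number at pairs $y_i,y_i'$. Let $r_i=|\bx_i(y_i)-\bx_i(y_i')|$. Then $r_i/s_i(y_i)$ and $r_i/s_i(y_i')$ tend to infinity, and $(c_i(y_i')-c_i(y_i))/r_i$ subconverges to some $z\neq0$. The profiles at $(\bx_i(y_i),r_i)$ and $(\bx_i(y_i'),r_i)$ differ by translation by $z$. By Lemma \ref{regimes}(1), both are positive multiples of $\delta_0$. This is impossible, so $\eta_i\to0$.

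Define the two components of $\gamma_i$ by
\[
\gamma_i^j(y)=\inf_{y'\in G_i}\big(c_i^j(y')+\eta_i|y-y'|+\eta_iK_is_i(y')\big),\qquad j=1,2 .
\]
They are $\eta_i$-Lipschitz. By the definition of $\eta_i$, we have $|\gamma_i^j-c_i^j|\leq\eta_iK_is_i$ on $G_i$. This gives \eqref{close} and (a1).

Now take any $y_i,r_i$ with $|y_i|\leq2$ and $\lambda\fr_i(y_i)\leq r_i\leq1$, along any subsequence. Choose $y_i'\in G_i$ with $|y_i-y_i'|+K_is_i(y_i')\leq2r_i/\lambda$. Then
\[
r_i/s_i(y_i')\to\infty,\qquad |y_i-y_i'|=O(r_i),\qquad |\gamma_i(y_i)-c_i(y_i')|=o(r_i).
\]
By Lemma \ref{regimes}(1), the energy measures of the rescalings at $((y_i,\gamma_i(y_i)),r_i)$ subconverge to $\tilde\theta\,dy\otimes\delta_0$ with $\tilde\theta\leq\theta$. As $y_i,r_i$ were arbitrary, (a3) holds, and (a2) holds with $\Lambda=3^k\omega_k\theta+1$.
\end{proof}

The main estimate is the following theorem. Its proof, in Sections \ref{s:graph}--\ref{s:rad}, uses only Section \ref{s:pre} and Definition \ref{anndef}.

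\begin{thm}\label{vanish}
For any cylindrical sequence and any annular data, $\mu_i(\A_i\cap\{|y|<1\})\to0$.
\end{thm}

\subsection{The energy identity}
We first show that on a suitable slice the whole mass $\theta$ is visible at the bubble scale.

\begin{prop}\label{noloss}
There are $y_i\in G_i$ such that the rescalings at $(\bx_i(y_i),s_i(y_i))$ have a cylindrical subsequence whose profile has mass $\theta$.
\end{prop}
\begin{proof}
Let $G_i'=G_i\cap B_1^k$ and
\[
\ell_i(K)=\int_{G_i'}\big(\theta-\Theta_i(\bx_i(y),Ks_i(y))\big)_+\,dy .
\]
We claim that $\ell_i(2K_i)\to0$ whenever $K_i$ is as in Proposition \ref{exist}.

Fix $\lambda\in(0,\frac1{10})$. Put $t_i=\lambda\fr_i$ and $\mathcal C_i=\{|y|<1,\ \rho_i\leq\lambda t_i(y)\}$. Theorem \ref{vanish} for the data $(\gamma_i,\lambda^2\fr_i)$ gives $\mu_i(\mathcal C_i)\geq\omega_k\theta-o(1)$. Let $x'=(y',z')\in\mathcal C_i$ and $|y-y'|<(1-4\lambda)t_i(y')$. As $t_i$ is $\lambda$-Lipschitz, $|t_i(y)-t_i(y')|\leq\lambda t_i(y')$. Moreover
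\[
\dist_{g_i}\big(x',(y,\gamma_i(y))\big)\leq(1-3\lambda+o(1))\,t_i(y')<t_i(y).
\]
All these $y$ lie in a ball $B^k_{R_i}$ with $R_i\to1$. By Fubini's theorem,
\[
\int_{B^k_{R_i}}\Theta_i\big((y,\gamma_i(y)),t_i(y)\big)\,dy\geq\Big(\frac{1-4\lambda}{1+\lambda}\Big)^k\mu_i(\mathcal C_i).
\]
The integrand is uniformly bounded, by (a2) for $(\gamma_i,\lambda\fr_i)$. So restricting the integral to $G_i'$ changes it by $o(1)$.

For $y\in G_i'$ we have $t_i(y)\leq K_is_i(y)$. By \eqref{almost} and \eqref{close}, uniformly in $y$,
\begin{align*}
\Theta_i\big((y,\gamma_i(y)),t_i(y)\big)&\leq\Theta_i\big((y,\gamma_i(y)),K_is_i(y)\big)+o(1)\\
&\leq\Theta_i\big(\bx_i(y),(1+4\eta_i)K_is_i(y)\big)+o(1)\\
&\leq\Theta_i\big(\bx_i(y),2K_is_i(y)\big)+o(1).
\end{align*}
Letting $i\to\infty$ and then $\lambda\to0$, we find
\[
\liminf_{i\to\infty}\int_{G_i'}\Theta_i(\bx_i(y),2K_is_i(y))\,dy\geq\omega_k\theta .
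\]
This integrand is at most $\theta+o(1)$, and $|G_i'|\leq\omega_k$. The claim follows.

The claim holds along every subsequence. A diagonal argument therefore gives
\[
\lim_{K\to\infty}\limsup_{i\to\infty}\ell_i(K)=0 .
\]
Choose $L_j$ with $\limsup_i\ell_i(L_j)<4^{-j}$ for $j\geq1$. If $n_i\to\infty$ slowly enough, then $\sum_{j\leq n_i}2^j\ell_i(L_j)\leq1$. Since $|G_i'|\to\omega_k$, there is $y_i\in G_i'$ with
\[
\Theta_i(\bx_i(y_i),L_js_i(y_i))\geq\theta-C2^{-j}\qquad\text{for all }j\leq n_i .
\]
By \eqref{limtheta}, the resulting profile has mass at least $\theta$. We already know that its mass is at most $\theta$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{flat} and \ref{main}, assuming Theorem \ref{vanish}]
We prove Theorem \ref{flat} for $\theta\leq n\varepsilon_1/2$ by induction on $n$. If $n=1$, then $\theta=0$ by Lemma \ref{structure}.

For the inductive step let $\theta>0$, and take the rescaled sequence of Proposition \ref{noloss}. By Lemmas \ref{structure} and \ref{regimes}(2), its profile is $\frac12|db|^2dz+\sum\theta_j\delta_{z_j}$, where $b$ is constant or a bubble, and
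\[
\theta=E(b)+\sum_j\theta_j,\qquad\theta_j\leq\theta-\varepsilon_1/2 .
\]
Rescale this sequence about $(0,z_j)$, with radii tending to zero sufficiently slowly. The result is cylindrical with profile $\theta_j\delta_0$, so $\theta_j$ is a finite sum of energies of its bubbles. Bubbles of these rescaled sequences are bubbles of the original one. This completes the induction.

Theorem \ref{main} follows from Theorem \ref{flat} and Proposition \ref{rect}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{constrained}]
The statement is local, so we work on a relatively compact open set. Let $F$ be the Chen--Struwe potential. For a smooth map $v$ into $N$, the field $\xi=\Delta v-\tau(v)$ is normal to $N$. Put $v^\epsilon=v+\frac12\epsilon^2\xi$. For small $\epsilon$ we have $DF(v^\epsilon)=\epsilon^2\xi$, and hence
\begin{equation}\label{lift}
\tau_\epsilon(v^\epsilon)=\tau(v)+\tfrac12\epsilon^2\Delta\xi,\qquad \epsilon^{-2}F(v^\epsilon)=\tfrac14\epsilon^2|\xi|^2 .
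\end{equation}
Let $u_i=v_i^{\epsilon_i}$. If $\epsilon_i\to0$ fast enough, then $u_i-v_i\to0$ in $C^1$, and the differences of the energy densities and of the tensions tend to zero uniformly. The two sequences then have the same defect measure and the same bubbles. Theorem \ref{main} applies to $u_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flow}]
For $\zeta\in C_c^\infty(M)$,
\[
\frac{d}{dt}\int\zeta\,e_{\epsilon_i}(u_i)=-\int\zeta|\p_tu_i|^2-\int\langle\p_tu_i,du_i(\nabla\zeta)\rangle .
\]
So the functions $t\mapsto\int\zeta e_{\epsilon_i}(u_i(t))$ are bounded in $W^{1,1}_{loc}(I)$, and in particular locally uniformly bounded. Apply Helly's selection theorem to a countable dense family of functions $\zeta$. This gives a subsequence along which the energy measures converge for every $t$.

For each $t$, the maps $u_i(t)$ are bounded in $W^{1,2}_{loc}$, by Poincar\'e's inequality and because $\dist(u_i(t),N)\to0$ locally in measure. The curves $t\mapsto u_i(t)\in L^2_{loc}$ are locally equicontinuous. By the Arzel\`a--Ascoli theorem we may assume that $u_i(t)\rightharpoonup u(t)$ for every $t$. This defines $\nu_t$.

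Let $M'\Subset M$ be open. By Fatou's lemma, $\liminf_i\int_{M'}|\p_tu_i(t)|^2<\infty$ for a.e.\ $t$. For such $t$, Theorem \ref{main} applies on $M'$ to a further subsequence, because $\tau_{\epsilon_i}(u_i(t))=\p_tu_i(t)$. The defect measure of that subsequence is still $\nu_t$. Now exhaust $M$ by countably many sets $M'$. For harmonic map flows the argument is the same, with Corollary \ref{constrained} in place of Theorem \ref{main}.
\end{proof}

\section{Approximating graphs}\label{s:graph}
In Sections \ref{s:graph}--\ref{s:rad} we fix a cylindrical sequence with profile $\sigma$, together with annular data. We mostly omit the index $i$. Put
\[
\eta=|\gamma(0)|+\Lip\gamma+\|g-g_0\|_{C^1(B_{10})}\to0,\qquad
\hat\rho(y,z)=\min\big\{1,\max\{\rho(y,z),\fr(y)\}\big\}.
\]
We assume $\eta$ is small. Then $\{|y|<2,\ \hat\rho<1\}$ is contained in $\mathcal Q=B_2^k\times B_2^2$.

Fix an even function $0\leq\varphi\in C_c^\infty(B^k_{1/2})$ of integral one, and let $\varphi_r=r^{-k}\varphi(\cdot/r)$. Define
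\[
\bar\gamma_r=\varphi_r*\varphi_r*\gamma,\qquad
\beta_r=|\p_r\bar\gamma_r|+r|D^2\bar\gamma_r|,\qquad
\Phi_r(y,z)=z-\bar\gamma_r(y).
\]
Clearly
\begin{equation}\label{moll}
|\bar\gamma_r-\gamma|\leq\eta r,\qquad\Lip\bar\gamma_r\leq\eta,\qquad|\Phi_r|\leq2r\ \text{ where }\rho\leq r .
\end{equation}
The bending of these graphs, as seen from a point $x=(y,z)$, is measured by the truncated square function
\[
S(x)=\Big(\int_{\hat\rho(x)}^1\beta_r(y)^2\,\frac{dr}r\Big)^{1/2}.
\]

\begin{lem}\label{square}
We have $\int_{\mathcal Q}S^2\,d\mu\leq C\Lambda\eta^2$.
\end{lem}
\begin{proof}
Only the values of $\gamma$ on $B_4^k$ matter. Multiplying by a cutoff, we may assume for the Fourier estimate below that $\gamma$ has compact support and $\|D\gamma\|_{L^2}\leq C\eta$. Put
\[
\tilde\beta_r=2|(\p_r\varphi_r)*\gamma|+r|(D^2\varphi_r)*\gamma| .
\]
Then $\beta_r\leq\varphi_r*\tilde\beta_r$, so $\beta_r^2\leq\varphi_r*\tilde\beta_r^2$. Since $\varphi$ is even, $D\hat\varphi(0)=0$. Hence the Fourier transforms of $\p_r\varphi_r$ and $rD^2\varphi_r$ are bounded by $C|\xi|\min\{r|\xi|,(r|\xi|)^{-1}\}$. Plancherel's theorem gives
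\[
\int_0^\infty\!\!\int_{\R^k}\tilde\beta_r^2\,dy\,\frac{dr}r\leq C\|D\gamma\|_{L^2}^2\leq C\eta^2 .
\]

For $r<1$ and $y'\in\R^k$, consider the set
\[
Z(y',r)=\{x\in\mathcal Q:\ |y-y'|<r/2,\ \hat\rho(x)<r\}.
\]
If it contains a point $(y_0,z_0)$, then $(y_0,r)\in\mathcal W$ and $Z(y',r)\subset B_{3r}(y_0,\gamma(y_0))$. So $\mu(Z(y',r))\leq\Lambda r^k$ by (a2). Fubini's theorem yields
\[
\int_{\mathcal Q}S^2d\mu\leq C\int_0^1\!\!\int_{\R^k}\tilde\beta_r(y')^2\,\frac{\mu(Z(y',r))}{r^k}\,dy'\,\frac{dr}r\leq C\Lambda\eta^2 .\qedhere
\]
\end{proof}

\begin{lem}\label{hardy}
At every point with $\hat\rho<1$,
\[
\int_{\hat\rho}^1|\Phi_r|\,|D^2\bar\gamma_r|\,\frac{dr}r\leq C(S+S^2).
\]
\end{lem}
\begin{proof}
By \eqref{moll}, $|\Phi_r|\leq2\hat\rho+\int_{\hat\rho}^r\beta_s\,ds$. Hence $|\Phi_r|^2\leq8\hat\rho^2+2r\int_{\hat\rho}^r\beta_s^2\,ds$. Exchanging the order of integration gives
\[
\int_{\hat\rho}^1\frac{|\Phi_r|^2}{r^2}\,\frac{dr}r\leq4+2S^2 .
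\]
Now use $|D^2\bar\gamma_r|\leq\beta_r/r$ and the Cauchy--Schwarz inequality.
\end{proof}

\section{Vanishing of energy in annular regions: angular energy}\label{s:ang}
On $\A$ let $n=(0,z-\gamma(y))/\rho$, and let $\alpha$ be its rotation by $\pi/2$ in the $z$-plane. Together with the $y$-directions, these vectors form a $g_0$-orthonormal frame. Thus
\begin{equation}\label{split}
2e=|\p_nu|^2+|\p_\alpha u|^2+O(h+\eta e).
\end{equation}

\begin{thm}\label{angular}
We have $\int_{\A_i}|\p_\alpha u_i|^2\to0$.
\end{thm}

We begin with a single shell. Let
\[
\Omega=B_1^k\times\{1/4<|z|<2\},\qquad\Omega_K=B_2^k\times\{1/K<|z|<K\},
\]
and let $\alpha_0$ be the unit angular direction around $\{z=0\}$.

\begin{lem}\label{shell}
There is $C_0=C_0(m)$ such that for every $K\geq100$ there is $\delta_K>0$ with the following property. If $(g,\epsilon,u)$ satisfies $\|g-g_0\|_{C^3(\Omega_K)}+\mu(\Omega_K)\leq\delta_K$, then
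\[
\int_\Omega|\p_{\alpha_0}u|^2\leq\frac{C_0}K\,\mu(\Omega_K)+\frac1{\delta_K}\int_{\Omega_K}h .
\]
\end{lem}
\begin{proof}
Fix $K$, and suppose the inequality fails for triples $(g_j,\epsilon_j,u_j)$ with $\delta_K=1/j$. Then $E_j=\mu_j(\Omega_K)$ is positive and tends to zero, and $\int_{\Omega_K}h_j=o(E_j)$. Let $\xi_j$ be the mean of $u_j$, and put $v_j=(u_j-\xi_j)/\sqrt{E_j}$. Along a subsequence, $\epsilon_j$ converges in $[0,\infty]$ and $v_j\rightharpoonup v$ in $W^{1,2}(\Omega_K)$. Here $v=v(z)$ and $\int_{\Omega_K}|dv|^2\leq2$.

Cover $\overline\Omega$ by finitely many small balls and apply Theorem \ref{small} to their rescalings. On each of them $\E\leq CE_j$ and $\D=o(E_j)$. So $dv_j$ is within distance $o(1)$ of the compact set $[0,C]\cdot\mathcal K$. Therefore $dv_j\to dv$ strongly in $L^2(\Omega)$, and
\begin{equation}\label{contra}
\int_\Omega|\p_{\alpha_0}v|^2\geq C_0/K .
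\end{equation}

We next show that $v$ is harmonic. If $\lim\epsilon_j>0$, then $\|\Delta u_j\|_{L^1}=o(\sqrt{E_j})$ by \eqref{eq}, which suffices. If $\epsilon_j\to0$, we may assume that $u_j$ converges in $L^2$ to a point $\xi\in N$. For a test function $\phi$, \eqref{eq} gives
\[
\int\langle du_j,P(u_j)d\phi\rangle=O(E_j)+o(\sqrt{E_j}).
\]
Dividing by $\sqrt{E_j}$, we see that $P(\xi)v$ is harmonic. By \eqref{pot}, $\fn(u_j)/\sqrt{E_j}\to0$ in $L^2$. Its differential $D\fn(u_j)\,dv_j$ converges in distributions to $(\mathrm{Id}-P(\xi))\,dv$, which must therefore vanish. So $v$ is harmonic in this case too.

Write $z=\exp(t+\mathrm i\vartheta)$ and $\Xi(t)=\int_0^{2\pi}|v_\vartheta|^2d\vartheta$. Since $v_{tt}+v_{\vartheta\vartheta}=0$, Wirtinger's inequality gives
\[
\Xi''=2\int_0^{2\pi}\big(|v_{\vartheta t}|^2+|v_{\vartheta\vartheta}|^2\big)\,d\vartheta\geq\Xi .
\]
Also $\int_{-\log K}^{\log K}\Xi\leq C(m)$. Choose $t_\pm$ with $\pm t_\pm\in(\log K-1,\log K)$ and $\Xi(t_\pm)\leq C(m)$. By the maximum principle,
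\[
\Xi(t)\leq C(m)\big(\exp(t-t_+)+\exp(t_--t)\big)\qquad(t_-\leq t\leq t_+).
\]
Hence $\int_\Omega|\p_{\alpha_0}v|^2\leq C(m)/K$. This contradicts \eqref{contra} if $C_0(m)$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{angular}]
Fix $K\geq100$, and let $i$ be so large that $4K\eta\leq1$. For each $r=2^{-j}$, $j\geq0$, choose a maximal $r$-separated subset $Y_r$ of $\{y:(y,r)\in\mathcal W\}$.

Let $(y,z)\in\A$ with $r/2<\rho\leq r$. Then $(y,r)\in\mathcal W$, so $|y-y'|<r$ for some $y'\in Y_r$. As $|\gamma(y)-\gamma(y')|\leq\eta r$, the point lies in $(y',\gamma(y'))+r\Omega$. At this point $\alpha$ differs by $O(\eta)$ from the angular direction of that shell.

On $\Omega_K(y',r)$ we have $r/(2K)<\rho<2Kr$. So every point belongs to at most $C\log K$ of the sets $\Omega_K(y',r)$, as $r$ and $y'\in Y_r$ vary. All these sets lie in $\mathcal Q_K=B_4^k\times B^2_{K+1}$.

By (a3), for large $i$ Lemma \ref{shell} applies to all the rescalings at $((y',\gamma(y')),r)$. We scale back, using $r\leq1$ for the tension term, and sum. This gives
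\[
\int_{\A}|\p_\alpha u|^2\leq C\log K\Big(\big(K^{-1}+\eta\big)\mu(\mathcal Q_K)+\delta_K^{-1}\int_{\mathcal Q_K}h\Big).
\]
Since $\limsup_i\mu_i(\mathcal Q_K)\leq4^k\omega_k\sigma(\R^2)$, we conclude that
\[
\limsup_{i\to\infty}\int_{\A_i}|\p_\alpha u_i|^2\leq C\sigma(\R^2)\,\frac{\log K}K .
\]
Now let $K\to\infty$.
\end{proof}

\section{Vanishing of energy in annular regions: radial energy}\label{s:rad}
It remains to bound the full energy by the angular energy.

\begin{prop}\label{radial}
For large $i$,
\[
\mu(\A\cap\{|y|<1\})\leq\int_\A|\p_\alpha u|^2+C\int_{\mathcal Q}\Big((\eta+S+S^2)\,e+\sqrt{eh}+h\Big).
\]
\end{prop}
\begin{proof}
\emph{Step 1: normal dilation at one scale.} Let $\Gamma_r$ be the $2\times2$ matrix with entries $g(\nabla\Phi_r^j,\nabla\Phi_r^l)$. On $\mathcal Q$ define
\[
\mathbf e_{r,j}=\sum_{l=1}^2(\Gamma_r^{-1})_{jl}\nabla\Phi_r^l,\qquad V_r=\sum_{j=1}^2\Phi_r^j\,\mathbf e_{r,j}.
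\]
The field $\mathbf e_{r,j}$ is a smooth function of $g$ and $D\bar\gamma_r$. By \eqref{moll},
\begin{equation}\label{frame}
\mathbf e_{r,j}=\p_{z_j}+O(\eta),\qquad|\nabla\mathbf e_{r,j}|\leq C(|D^2\bar\gamma_r|+\eta).
\end{equation}
We have $\nabla V_r=\Pi_r+\sum_j\Phi_r^j\nabla\mathbf e_{r,j}$. Here $\Pi_r=\sum_j\mathbf e_{r,j}\otimes d\Phi_r^j$ is exactly the $g$-orthogonal projection onto the span of $\nabla\Phi_r^1$ and $\nabla\Phi_r^2$. Because this projection has rank two,
\[
T:\Pi_r=2e-|du\circ\Pi_r|^2\geq0 .
\]
Therefore $T:\nabla V_r\geq-Ce|\Phi_r|(|D^2\bar\gamma_r|+\eta)$. By Lemma \ref{hardy} and \eqref{moll},
\begin{equation}\label{bulk}
\int_{\hat\rho}^1T:\nabla V_r\,\frac{dr}r\geq-C(\eta+S+S^2)\,e .
\end{equation}

\emph{Step 2: the test field.} Fix $\zeta\in C_c^\infty(B_2^k)$ with $0\leq\zeta\leq1$ and $\zeta=1$ on $B_1^k$. Put
\[
W(x)=\int_{\hat\rho(x)}^1V_r(x)\,\frac{dr}r,\qquad X=\zeta(y)W .
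\]
For each $i$, the function $\hat\rho$ is Lipschitz and has a positive lower bound on $\mathcal Q$. So $X$ is Lipschitz, with compact support in $\mathcal Q$. Almost everywhere,
\begin{equation}\label{three}
T:\nabla X=\zeta\int_{\hat\rho}^1T:\nabla V_r\,\frac{dr}r-\zeta\,T\Big(\frac{V_{\hat\rho}}{\hat\rho},\nabla\hat\rho\Big)+T(W,\nabla\zeta).
\end{equation}
All three terms vanish a.e.\ on $\{\hat\rho=1\}$, and the first is bounded below by \eqref{bulk}.

\emph{Step 3: the remaining terms.} Suppose $\xi\in\{0\}\times\R^2$ and $\xi'\in\R^k\times\{0\}$ have length at most $C$. The definition of $T$ gives
\begin{equation}\label{mixed}
\big|T\big(\xi+O(\eta),\xi'+O(\eta)\big)\big|\leq C\big(\eta e+|du||\p_yu|\big)\leq C\big(\eta e+\sqrt{eh}\big).
\end{equation}
By \eqref{moll} and \eqref{frame}, on $\{\hat\rho<1\}$ both $W$ and $V_{\hat\rho}/\hat\rho$ have the form $\xi+O(\eta)$. The gradients of $\zeta$ and $\fr$ have the form $\xi'+O(\eta)$. So \eqref{mixed} bounds the third term of \eqref{three}. It also bounds the second term on $\{\rho\leq\fr<1\}$, where $\nabla\hat\rho=\nabla\fr$ almost everywhere.

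What is left is the second term on $\A$, where $\hat\rho=\rho$. There $\nabla\rho=n+O(\eta)$. Also $V_\rho/\rho=n+O(\eta)$, because $|\bar\gamma_\rho-\gamma|\leq\eta\rho$. Using \eqref{split}, we find
\[
-T\Big(\frac{V_\rho}\rho,\nabla\rho\Big)=|\p_nu|^2-e+O(\eta e)=e-|\p_\alpha u|^2+O(h+\eta e).
\]
Finally $|X|\leq C$, so the right side of \eqref{stress} is at most $C\int_{\mathcal Q}\sqrt{eh}$. Integrating \eqref{three} proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{vanish}]
The energies $\mu_i(\mathcal Q)$ are bounded, while $\eta\to0$ and $\int_{\mathcal Q}h_i\to0$. By Lemma \ref{square} and the Cauchy--Schwarz inequality, the last integral in Proposition \ref{radial} tends to zero. The angular term tends to zero by Theorem \ref{angular}.
\end{proof}

\section{Sharpness of the exponent}\label{s:sharp}
\begin{proof}[Proof of Proposition \ref{sharp}]
Let $b$ be a harmonic sphere and $\xi_0=b(\infty)$. As $\lambda\to0$, the maps $b(\cdot/\lambda)$ converge to $\xi_0$ in $C^2_{loc}(\R^2\setminus\{0\})$. Choose $\phi\in C_c^\infty(B^2_{1/2})$ equal to $1$ on $B^2_{1/3}$, and for small $\lambda$ put
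\[
b_\lambda(z)=\pi\big(\xi_0+\phi(z)(b(z/\lambda)-\xi_0)\big).
\]
Then $\tau(b_\lambda)\to0$ uniformly, and $\frac12|db_\lambda|^2dz\to E(b)\delta_0$.

For $(x',x_m)\in\R^{m-1}\times\R$ define $v_\lambda(x',x_m)=b_\lambda(|x'|-1,x_m)$. This map is smooth, and it equals $\xi_0$ outside $B_2$ and where $|x'|\leq\frac12$. Its energy tends to $E_*=\Hau^k(\Sp^k)E(b)$, and $v_\lambda\to\xi_0$ in $L^2$. Its tension is
\[
\tau(v_\lambda)=\tau(b_\lambda)+\frac k{|x'|}\,\p_1b_\lambda .
\]
This is bounded in $L^2$ and tends to zero almost everywhere. Hence it tends to zero in $L^p$ for every $p<2$.

Every finite measure $\nu$ on the torus is a weak limit of measures $E_*r_i^k\sum_j\delta_{x_{ij}}$, where $r_i\to0$ and, for each $i$, the balls $B_{2r_i}(x_{ij})$ are disjoint. Indeed, it suffices to approximate finite sums of point masses. Since $k\geq1$, we have $r_i^k\to0$. Each point mass then requires $O(r_i^{-k})$ balls, and these fit into a ball of radius $O(r_i^{2/m})$.

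Let $w_i(x)=v_{\lambda_i}((x-x_{ij})/r_i)$ on $B_{2r_i}(x_{ij})$, and let $w_i=\xi_0$ elsewhere. If $\lambda_i\to0$ fast enough, then
\[
w_i\rightharpoonup\xi_0,\qquad\tfrac12|dw_i|^2dx\to\nu,\qquad\|\tau(w_i)\|_{L^{2-1/i}}\leq1/i .
\]
By \eqref{lift}, the maps $u_i=w_i^{\epsilon_i}$ have the required properties when $\epsilon_i\to0$ fast enough.
\end{proof}

\begin{thebibliography}{99}
\bibitem{CS} Y.~Chen and M.~Struwe, \emph{Existence and partial regularity results for the heat flow for harmonic maps}, Math. Z. 201 (1989), 83--103.
\bibitem{DWW} Z.~Dai, H.~Wang and W.~Wang, \emph{$W^{2,1}$ estimate for stationary harmonic maps}, arXiv:2612.14977.
\bibitem{DS} G.~David and S.~Semmes, \emph{Singular integrals and rectifiable sets in $\R^n$}, Ast\'erisque 193 (1991).
\bibitem{DT} W.~Ding and G.~Tian, \emph{Energy identity for a class of approximate harmonic maps from surfaces}, Comm. Anal. Geom. 3 (1995), 543--554.
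\bibitem{Do} J.~R.~Dorronsoro, \emph{A characterization of potential spaces}, Proc. Amer. Math. Soc. 95 (1985), 21--31.
\bibitem{Fe} H.~Federer, \emph{Geometric measure theory}, Springer, 1969.
\bibitem{Hed} L.~I.~Hedberg, \emph{On certain convolution inequalities}, Proc. Amer. Math. Soc. 36 (1972), 505--510.
\bibitem{Hel} F.~H\'elein, \emph{R\'egularit\'e des applications faiblement harmoniques entre une surface et une vari\'et\'e riemannienne}, C. R. Acad. Sci. Paris S\'er. I 312 (1991), 591--596.
\bibitem{Jo} J.~Jost, \emph{Two-dimensional geometric variational problems}, Wiley, 1991.
\bibitem{Li1} X.~Li, \emph{Energy identity for Ginzburg--Landau approximation of harmonic maps}, arXiv:2503.23675.
\bibitem{Li2} X.~Li, \emph{Hessian estimates for stationary harmonic maps}, arXiv:2612.13666.
\bibitem{Lin} F.-H.~Lin, \emph{Gradient estimates and blow-up analysis for stationary harmonic maps}, Ann. of Math. 149 (1999), 785--829.
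\bibitem{LR} F.-H.~Lin and T.~Rivi\`ere, \emph{Energy quantization for harmonic maps}, Duke Math. J. 111 (2002), 177--193.
\bibitem{LW1} F.-H.~Lin and C.~Wang, \emph{Harmonic and quasi-harmonic spheres}, Comm. Anal. Geom. 7 (1999), 397--429.
\bibitem{LW2} F.-H.~Lin and C.~Wang, \emph{Harmonic and quasi-harmonic spheres, Part II}, Comm. Anal. Geom. 10 (2002), 341--375.
\bibitem{LW3} F.-H.~Lin and C.~Wang, \emph{Harmonic and quasi-harmonic spheres, Part III. Rectifiability of the parabolic defect measure and generalized varifold flows}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 19 (2002), 209--259.
\bibitem{Mo} R.~Moser, \emph{Energy concentration for almost harmonic maps and the Willmore functional}, Math. Z. 251 (2005), 293--311.
\bibitem{NV1} A.~Naber and D.~Valtorta, \emph{Energy identity for stationary Yang Mills}, Invent. Math. 216 (2019), 847--925.
\bibitem{NV2} A.~Naber and D.~Valtorta, \emph{Energy identity for stationary harmonic maps}, arXiv:2401.02242.
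\bibitem{Pa} T.~H.~Parker, \emph{Bubble tree convergence for harmonic maps}, J. Differential Geom. 44 (1996), 595--633.
\bibitem{Pr} D.~Preiss, \emph{Geometry of measures in $\R^n$: distribution, rectifiability, and densities}, Ann. of Math. 125 (1987), 537--643.
\bibitem{SU} J.~Sacks and K.~Uhlenbeck, \emph{The existence of minimal immersions of $2$-spheres}, Ann. of Math. 113 (1981), 1--24.
\bibitem{WWZ} W.~Wang, D.~Wei and Z.~Zhang, \emph{Energy identity for approximate harmonic maps from surface to general targets}, J. Funct. Anal. 272 (2017), 776--803.
\end{thebibliography}
\end{document}
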